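# Local well-posedness of the Einstein vacuum equations below $H^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Einstein vacuum equations on $\mathbb T^3$, in the constant mean curvature spatiallyharmonic gauge, are locally well-posed in $H^s\times H^{s-1}$ for $s>2-\frac1{44}$. No smallness or symmetry is assumed, and uniqueness is unconditional. This goes below the regularity of the bounded $L^2$ curvature theorem. The proof uses no information on null hypersurfaces of the rough metric. It combines a modified energy, which exists because gravitational waves have helicity two, with Tataru's Strichartz estimates with loss.

## 1. Introduction

We consider vacuum metrics $-n^2dt^2+g_{ij}(dx^i+Y^idt)(dx^j+Y^jdt)$ on $I\times\mathbb T^3$, with second fundamental form $k$, in the gauge
$$\operatorname{tr}k=t<0,\qquad g^{ij}\Gamma^l_{ij}=0,\qquad \textstyle\int Y\,dx=0. \tag{1.1}$$
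With $\Delta=g^{ij}\partial_i\partial_j$, the equations are [AM, Wa]
$$\begin{gathered}
\partial_tg=-2nk+\mathcal L_Yg,\qquad \partial_tk=-\nabla^2n+n(\mathrm{Ric}+tk-2k\cdot k)+\mathcal L_Yk,\\
\mathrm{Scal}=|k|^2-t^2,\qquad \operatorname{div}k=0,\\
-\Delta n+|k|^2n=1,\qquad \Delta Y^l=-2nk^{ij}\Gamma^l_{ij}+2k^{il}\partial_in-tg^{il}\partial_in .
\end{gathered}\tag{1.2}$$

Put $\mathcal H^s=H^s\times H^{s-1}$ and $\mathbf B^\tau=B^\tau_{2,\infty}$. A pair $(g_0,k_0)$ is *admissible* at time $t_0$ if it satisfies the constraints and the first two gauge conditions. An *$\mathcal H^s$ solution* on a compact interval $I\subset(-\infty,0)$ is a distributional solution of (1.1)–(1.2) with $(g,k)\in L^\infty\mathcal H^s$, $(n,Y)\in L^\infty H^s$, and $g$ uniformly positive.

### Previous results

The classical theory [CB, HKM] requires $s>5/2$. After the work of Bahouri–Chemin [BC] and Tataru [Ta], the range $s>2$ was reached in wave coordinates by Klainerman–Rodnianski [KR] and Smith–Tataru [ST]. Wang [Wa] reached it in the constant mean curvature spatially harmonic gauge. In wave coordinates the case $s=2$ fails [EL].

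The best known result is the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel [KRS], localized in [Cz]. It bounds from below the lifespan of smooth, maximally foliated solutions in terms of norms at the level $s=2$. Below that level the null injectivity radius is not controlled. For this reason [KRS] conjecture that no well-posedness result holds for general data with $s<2$. To my knowledge, all results below $H^2$ have required symmetry, or extra regularity in some directions as in [LR].

### The new result

**Theorem 1.** *Let $s>2-\frac1{44}$ and $t_0<0$.*

**(a) Existence.** *For every $R$ there is $T>0$ such that each admissible datum with $\|(g_0,k_0)\|_{\mathcal H^s}\le R$ and $g_0\ge R^{-1}$ has a solution $(g,k)\in C(I;\mathcal H^s)$ on $I=[t_0-T,t_0+T]$.*

**(b) Unconditional uniqueness.** *Any two $\mathcal H^s$ solutions on an interval containing $t_0$ satisfy*
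$$\sup_t\|(g-g',k-k')(t)\|_{\mathbf B^{1/2}\times\mathbf B^{-1/2}}\le C\|(g-g',k-k')(t_0)\|_{\mathbf B^{1/2}\times\mathbf B^{-1/2}},$$
*where $C$ depends only on the interval, their $L^\infty\mathcal H^s$ norms and their ellipticity constants.*

**(c) Regularity and continuity.** *If the datum in (a) lies in $\mathcal H^{s'}$ with $s'\ge s$, then the solution lies in $C(I;\mathcal H^{s'})$ and depends continuously on the datum in these norms.*

The theorem concerns the torus and the gauge (1.1). Other topologies are not treated, and I do not claim that the exponent is optimal. Rough constant mean curvature data are constructed in [Ma], and those whose metric is $H^s$-close to a flat one can always be put in harmonic coordinates.

### Method

For $s>2-\frac1{44}$, Tataru's estimates give $g\in L^2_tC^{3/4}_x$. We show that this suffices for energy estimates, in place of the usual condition $\partial g\in L^1_tL^\infty_x$.

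A quarter turn about the direction of propagation reverses the sign of a gravitational wave. Hence every covariant cubic interaction vanishes to second order at collinear frequencies, which is the order to which the resonance function vanishes. A related cancellation is known for soft gravitons [We]. We use it in a trilinear normal form when the frequencies are not far apart. When one frequency is very low, we use it to build an energy symbol by induction on frequency.

The use of modified energies constructed in this inductive way follows Ai–Ifrim–Tataru [AIT] on timelike minimal surfaces, and is related to Tao's renormalization [Tao]. Moschidis–Rodnianski [MR] treat minimal surfaces using only Strichartz estimates with loss.

### Conventions

By (c), it suffices to take $\frac{87}{44}<s<2$. Fix
$$\beta=\tfrac{19}{44},\qquad \rho=s-\tfrac34>\tfrac{27}{22}.$$
Frequencies $\lambda,\mu,\nu\ge1$ are dyadic. We write $u_\lambda=P_\lambda u$. For $\lambda\geq 2$ the projection $P_\lambda$ has symbol $\chi(\xi/\lambda)$, with $\chi$ real, even and supported in $\frac12\le|\xi|\le2$. The norms $\|\cdot\|_p$ and the gradient $\partial$ are spatial.

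We use the following standard facts, and the Besov versions obtained from them by interpolation.

**(P)** $H^p\cdot H^q\subset H^r$ if $p+q>0$, $p,q\ne\frac32$ and $r\le\min(p,q,p+q-\frac32)$.

**(E)** For admissible data, $\|f\|_{H^{\tau+2}}\lesssim\|\Delta f\|_{H^\tau}+|\int f|$ when $|\tau|\le1$ (cf. [Ma]). By coercivity and $k\in L^4$, the operator $-\Delta+|k|^2:H^{\tau+2}\to H^\tau$ is then boundedly invertible for $-1\le\tau\le-\frac12$.

**(T)** For $0<r<1$,
$$\|P_\lambda(fu)\|_2\lesssim\sum_{\mu\gtrsim\lambda}\big(\|f_{\lesssim\mu}\|_\infty\|u_\mu\|_2+\|f_\mu\|_2\|u_{\lesssim\mu}\|_\infty\big),$$
$$\|[P_\lambda,f]u\|_2\lesssim\sum_{\mu\gtrsim\lambda}\big(\mu^{-r}\|f\|_{C^r}\|u_\mu\|_2+\|f_\mu\|_2\|u_{\lesssim\mu}\|_\infty\big).$$

## 2. The equations and their null structure

Put $\gamma=g^{-1}$, $N=(n,Y)$, $G=(\gamma,N)$ and $D=\partial_t-Y\cdot\partial$. The main unknown is
$$U=(J,K),\qquad J_a^{ij}=\partial_a\gamma^{ij},\qquad K^{ij}=2k^{ij}.$$
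It takes values in $\mathcal V=((\mathbb R^3)^*\otimes S^2\mathbb R^3)\oplus S^2\mathbb R^3$. The metric induces an inner product $\langle\cdot,\cdot\rangle_\gamma$ on $\mathcal V$, with matrix $\mathfrak g(\gamma)$. We call an expression *natural* if it is $GL(3)$-equivariant. The symbol $*$ denotes a product whose coefficients are smooth functions of $G$.

In harmonic coordinates, $2\mathrm{Ric}^{ij}-\Delta\gamma^{ij}$ is a natural quadratic form in $J$. So (1.2) gives $D\gamma^{ij}=nK^{ij}-\gamma^{il}\partial_lY^j-\gamma^{jl}\partial_lY^i$ and
$$LU:=(D-nA^a(\gamma)\partial_a)U=nQ(U,U)+\Lambda(\gamma)\partial^2N+U*\partial N. \tag{2.1}$$
Here $Q=Q_\gamma$ is natural and symmetric, and
$$A(\xi)(J,K)=(\xi\otimes K,\ \gamma^{ab}\xi_aJ_b),$$
$$\Lambda(\xi)(n,Y)=-\big(\xi_a(\xi^iY^j+\xi^jY^i),\ 2\xi^i\xi^jn\big).$$
The matrix $A(\xi)$ is symmetric for $\langle\cdot,\cdot\rangle_\gamma$ and affine in $\gamma$. We write $A^a(\gamma+h)=A^a(\gamma)+\dot A^a(h)$ and $\dot A(h,\xi)=\dot A^a(h)\xi_a$.

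The constraints and the differentiated gauge conditions give
$$\mathcal CU:=\mathcal C^a(\gamma)\partial_aU=U*U, \tag{2.2}$$
where the components of $\mathcal CU$ are
$$\partial_aJ_b-\partial_bJ_a,\quad \partial_cJ_i^{il}-\tfrac12\gamma^{il}g_{ab}\partial_cJ^{ab}_i,\quad g_{ij}\gamma^{ab}\partial_aJ^{ij}_b,\quad g_{ij}\partial_aK^{ij},\quad\partial_iK^{ij}.$$
Hence, for $\xi\ne0$, we have $\ker\mathcal C(\xi)=E_+\oplus E_-$, where
$$E_\pm(\gamma,\xi)=\{(\pm|\xi|_\gamma^{-1}\xi\otimes H,\ H):\ H^{ij}\xi_j=0,\ g_{ij}H^{ij}=0\}.$$

Let $\Pi_\pm$ be the orthogonal projections onto these planes. Put $\Pi_0=1-\Pi_+-\Pi_-$ and $c^j=\partial_{\xi_j}|\xi|_\gamma$. Direct substitution gives
$$\begin{gathered}A(\xi)\Pi_\pm=\Pi_\pm A(\xi)=\pm|\xi|_\gamma\Pi_\pm,\qquad \Pi_\pm\Lambda(\xi)=0,\qquad\Pi_+(-\xi)=\Pi_-(\xi),\\ \Pi_+A^j\Pi_+=c^j\Pi_+,\qquad \Pi_+A^j\Pi_-=0.\end{gathered} \tag{2.3}$$
Differentiating the first identity gives $(\partial_\xi\Pi_+)\Pi_-=0$. Since $\mathcal C(\xi)$ has constant rank, $\Pi_0=Z(\gamma,\xi)\mathcal C(\xi)$ with $Z$ smooth and homogeneous of degree $-1$.

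Let $q(\gamma,\xi_1,\xi_2,\xi_3)$ be a smooth family of trilinear forms on $\mathcal V$. For $\iota\in\{\pm\}^3$, let $q_\iota$ be $q$ composed with $\Pi_{\iota_j}(\gamma,\xi_j)$ in the $j$-th slot and restricted to $\sum\xi_j=0$. We call $q$ *null* if each $q_\iota$ vanishes to second order at collinear triples of nonzero frequencies. Similarly, a family of linear forms $F(\gamma,\zeta)$ on $\mathcal V$ is *null* if $F(\gamma,\zeta)\Pi_\pm(\gamma,\eta)$ vanishes to second order where $\eta\parallel\zeta$. Multiplication by smooth scalar functions preserves both properties.

**Lemma 2 (helicity).**

*(a) If every $q_\iota$ is natural, then $q$ is null. Every natural $F$ is null.*

*(b) Let $T(\gamma,\zeta)[U]$ be a natural real bilinear form on $E_+(\gamma,\zeta)$ that depends linearly on $U\in\mathcal V$. Then its symmetric part equals $F(\gamma,\zeta)[U]\langle\cdot,\cdot\rangle_\gamma$ with $F$ null.*

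*Proof.* (a) Fix $\gamma$ and a collinear triple $\xi^0$. Let $O$ be the $\gamma$-rotation by $\pi/2$ about the common axis. It acts as $-1$ on each $E_\pm(\xi_j^0)$. For fixed $u_j\in E_{\iota_j}(\xi^0_j)$, the function $\phi(\xi)=q_\iota(\xi)[u_1,u_2,u_3]$ therefore satisfies $\phi(O\xi)=-\phi(\xi)$.

Thus $\phi(\xi^0)=0$, and $d\phi\circ O=-d\phi$ at $\xi^0$. The eigenvalues of $O$ on frequency space are $1,\pm i$, so $d\phi(\xi^0)=0$. This proves the claim, because $\Pi_{\iota_j}(\xi_j)$ maps $E_{\iota_j}(\xi_j^0)$ isomorphically onto $E_{\iota_j}(\xi_j)$ near $\xi^0$. The proof for $F$ is the same.

(b) Under rotations about $\zeta$, trace-free symmetric forms on $E_+$ have weights $\pm4$. The weights of $\mathcal V$ have modulus at most $3$. So the trace-free symmetric part vanishes, and (a) applies to the trace. ∎

## 3. Source terms and Strichartz estimates

Throughout Sections 3–6, solutions are defined on an interval $I\subset(-\infty,-1/R]$ with $|I|\le1$, and satisfy
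$$\|(g,k)\|_{L^\infty\mathcal H^s}\le R,\qquad R_0^{-1}\le g\le R_0. \tag{3.1}$$
Implicit constants may depend on $s,R,R_0$. First we have
$$n\approx1,\qquad\|N\|_{H^{2s-3/2}}+\|\partial_tN\|_{H^{2s-5/2}}+\|\partial_t\gamma\|_{H^{s-1}}+\|\partial_tU\|_{H^{s-2}}\lesssim1. \tag{3.2}$$
Indeed, the maximum principle gives $0<n\le3/t^2$. The identity $\int(|k|^2n-1)\,d\mathrm{vol}=0$ and the weak Harnack inequality give $n\gtrsim1$. By (E), $n$ is bounded in $H^2$. Since $U\otimes U\in H^{2s-7/2}$, (E) then bounds $N$. The evolution equations bound $\partial_t\gamma$ and $\partial_tU$. Finally, subtract the elliptic equations at times $t$ and $t'$. By (P) the resulting sources are $O(|t-t'|)$ in $H^{2s-9/2}$, so (E) bounds $\partial_tN$.

We treat two cases together. Each has an unknown $V$, an elliptic unknown $M$, and weights $b_\lambda$ with $\|V_\lambda\|_{L^\infty L^2}\le b_\lambda$.

**Case I (one solution).** Here $V=U$, $M=N$ and $W=2U$. The weights satisfy
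$$(\mu/\lambda)^{9/10}\le b_\lambda/b_\mu\le(\mu/\lambda)^{m_0}\qquad(\lambda\le\mu)$$
for some $m_0$, on which constants may depend. Since $|\operatorname{tr}k|\gtrsim1$, we have $b_1\gtrsim1$. One possible choice is $b_\lambda=C\lambda^{1-s}$.

**Case II (two solutions).** Here $V=U-U'$, $M=N-N'$, $W=U+U'$ and $h=\gamma-\gamma'$. We take
$$b_\lambda=d\lambda^{1/2},\qquad d=\sup_I\big(\|h\|_{\mathbf B^{1/2}}+\|V\|_{\mathbf B^{-1/2}}\big).$$
The coefficients in $*$ may also depend on $G'$.

Let $B_\delta(t)=1+\sup_\lambda\lambda^{-\delta}\|U_\lambda(t)\|_\infty$, adding the same quantity for $U'$ in Case II. By Bernstein's inequality, $B_{3/5}\lesssim1$. For $\frac14\le\delta\le\frac35$ and smooth $f$, the equation for $D\gamma$ and (3.2) give
$$\|f(G)\|_{C^{1-\delta}}\lesssim B_\delta,\qquad\|\partial_{t,x}G_{\le\lambda}\|_\infty\lesssim\min(B_\delta\lambda^\delta,\lambda^{5/2-s}). \tag{3.3}$$

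**Lemma 3.** *In Case I, for $\frac14\le\delta\le\frac35$,*
$$\lambda\|f(G)_\lambda\|_2\lesssim b_\lambda,\qquad \|(U*\partial N)_\lambda\|_2\lesssim B_{1/4}b_\lambda,$$
$$\lambda^2\|N_\lambda\|_2+\|(U*U)_\lambda\|_2+\|LU_\lambda\|_2+\|\mathcal CU_\lambda\|_2\lesssim B_\delta\lambda^\delta b_\lambda.$$

*Proof.* Moser's estimate gives $\lambda\|f(\gamma)_\lambda\|_2\lesssim b_\lambda$. By (3.2), the parts of $U\otimes U$ and $\partial^2N$ at frequencies $\lesssim\mu$ are $O(\mu^{5-2s})$ in $L^\infty$. So (T) gives $\|(f(\gamma)U\otimes U)_\lambda\|_2\lesssim B_\delta\lambda^\delta b_\lambda$.

Put $x_\lambda=\lambda^2\|N_\lambda\|_2$. Apply (E) to $N_\lambda$, and apply (T) to the elliptic sources and to $[P_\lambda,\gamma]\partial^2N$, with $r=s-\frac32$. This gives
$$x_\lambda\lesssim B_\delta\lambda^\delta b_\lambda+\sum_{\mu\gtrsim\lambda}\mu^{3/2-s}x_\mu.$$
We know $x_\mu\lesssim1$ and $b_\lambda\gtrsim\lambda^{-m_0}$, so finitely many iterations give the bound for $N$. Its case $\delta=\frac35$, with Moser's estimate, gives the bound for $f(G)$. Its case $\delta=\frac14$, $b_\lambda=C\lambda^{1-s}$ gives
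$$\|N\|_{\mathbf B^{s+3/4}}+\|\partial N\|_\infty\lesssim B_{1/4}. \tag{3.4}$$

Now (T) bounds $(U*\partial N)_\lambda$ by both $B_{1/4}b_\lambda$ and $\lambda^{1/4}b_\lambda$. It bounds the other terms in (2.1)–(2.2) by $B_\delta\lambda^\delta b_\lambda$. With $r=1-\delta$, it gives the same bound for $[P_\lambda,f(G)]\partial U$. ∎

**Lemma 4.** *In both cases*
$$LV=\mathcal N+\Lambda(\gamma)\partial^2M+\mathcal R,$$
*where $\mathcal N=nQ(U,U)$ in Case I and $\mathcal N=nQ(W,V)+n\dot A^a(h)\partial_aU'$ in Case II. Moreover,*
$$\lambda^2\|M_\lambda\|_2+\|LV_\lambda\|_2+\|\mathcal CV_\lambda\|_2\lesssim B_{1/4}\lambda^\beta b_\lambda, \tag{3.5}$$
$$\|\mathcal R_\lambda\|_2+\|[P_\lambda,f(\gamma)]\partial^2M\|_2+\|P_\lambda(N_{\gtrsim\lambda}f(\gamma)\partial V)\|_2\lesssim B_{1/4}^2b_\lambda. \tag{3.6}$$

*Proof.* In Case I, everything except the last term follows from Lemma 3 and (T). Since $f(\gamma)\partial U\in H^{s-2}$, the last term is at most $\sum_{\mu\gtrsim\lambda}\|N_\mu\|_2\mu^{7/2-s}\lesssim B_{1/4}b_\lambda$.

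In Case II we use the following estimate. If $\|f_\mu\|_3\lesssim\mu^{r-1}$, then the Hölder and Bernstein inequalities give
$$\|P_\lambda(f_\mu u_\nu)\|_2\lesssim\mu^{r-1}\min(\lambda,\mu,\nu)\|u_\nu\|_2.$$
Let $r-1<\tau<1$ and sum over $\mu,\nu$. If $r>0$, multiplication by $f$ maps $\mathbf B^\tau$ to $\mathbf B^{\tau-r}$. If $-1<r<0$, then $\|[P_\lambda,f]u\|_2\lesssim\lambda^{r-\tau}\|u\|_{\mathbf B^\tau}$.

Interpolation between $L^2$ and $L^\infty$ gives $\|(U,U')_\mu\|_3\lesssim B_{1/4}\mu^{\beta-1}$. Hence also $\|f(G)_\mu\|_3\lesssim B_{1/4}\mu^{\beta-2}$. Taking $(r,\tau)=(\beta,-\frac12)$ and $(1+\beta,\frac12)$, we get
$$\|(U,U')*V\|_{\mathbf B^{-1/2-\beta}}+\|h*\partial U'\|_{\mathbf B^{-1/2-\beta}}\lesssim B_{1/4}d.$$
By (P), (3.4) and Lemma 3, the terms
$$h*U'*U',\quad h*\partial^2N',\quad V*\partial N,\quad h*U'*\partial N' \tag{3.7}$$
are $O(B_{1/4}d)$ in $\mathbf B^{-1/2}$. Since $\beta<s-\frac32$, (P) also shows that
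$$M*U'*U',\quad U'*\partial M,\quad M*\partial U' \tag{3.8}$$
are $O(\|M\|_{\mathbf B^{3/2-\beta}})$ in $\mathbf B^{-1/2}$.

Subtract the two lapse equations, and then the two shift equations, whose sources involve $M$ only through $n-n'$. By (E) we obtain $\|M\|_{\mathbf B^{3/2-\beta}}\lesssim B_{1/4}d$. Subtracting (2.1) shows that $\mathcal R$ is a sum of terms (3.7)–(3.8). Subtracting (2.2) produces only terms already estimated. The commutator bound with $r=\beta-1$ gives (3.5) when $\tau=-\frac32$, and the second term of (3.6) when $\tau=-\frac12-\beta$.

Finally, $f(\gamma)\partial V$ is $O(d)$ in $\mathbf B^{-3/2}$. So the last term of (3.6) is bounded by
$$\sum_{\mu\gtrsim\lambda}\sum_{\nu\lesssim\mu}\lambda^{3/2}\|N_\mu\|_2\,\nu^{3/2}d\lesssim B_{1/4}d\lambda^{1/2}.\qquad∎$$

We use Tataru's Strichartz estimate [Ta] in the following form. Let $\Box=\mathbf g^{\alpha\alpha'}\partial_\alpha\partial_{\alpha'}$ have bounded coefficients and be uniformly hyperbolic with respect to $t$ on $I\times\mathbb R^3$. Suppose $|I|\,\|\partial_{t,x}^2\mathbf g\|_{L^1L^\infty}\le\mu^2$ with $\mu\ge1$. If $\frac1p+\frac1q=\frac12$, $2<p<\infty$, and $u$ has spatial frequency $\sim\lambda$, then
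$$\lambda^{1-2/p}\|u\|_{L^pL^q}\lesssim\mu^{1/p}\|\partial_{t,x}u\|_{L^\infty L^2}+\mu^{1/p-1}\|\Box u\|_{L^1L^2}. \tag{3.9}$$
Multiplication by a Schwartz function with compact Fourier support transfers this to $\mathbb T^3$.

**Lemma 5.** *Suppose $\|B_\delta\|_{L^2(I)}\lesssim1$ for some $\delta\in[\frac14,\frac35]$, and put $\sigma=\frac{1+\delta}{3-\delta}$. Let $u$ be $\mathcal V$-valued, of frequency $\sim\lambda$, with first component a gradient. If*
$$\|u\|_{L^\infty L^2}+\lambda^{-\sigma}\|Lu\|_{L^2L^2}\le1,$$
*then for each $\rho'>1+\sigma/2$ there is $p>2$ with $\|u\|_{L^pL^\infty}\lesssim\lambda^{\rho'}$.*

*Proof.* We may take $\lambda$ large. Put $\ell=\lambda^{2/(3-\delta)}$. Extend $G_{\le\ell}$ in time by repeated reflection, and mollify in $t$ at scale $\ell^{-1}$. Call the result $\tilde G$. By (3.3),
$$\|G-\tilde G\|_{L^2L^\infty}\lesssim\ell^{\delta-1}=\lambda^{\sigma-1},\qquad\|\partial^j_{t,x}\tilde G\|_{L^2L^\infty}\lesssim\lambda^{j\sigma}\quad(j=1,2).$$
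So $f=\tilde Lu$ has frequency $\sim\lambda$, and $\|f\|_{L^2L^2}\lesssim\lambda^\sigma$.

Set $y(t)=\int_{\inf I}^te^{-\lambda(t-t')}f(t')\,dt'$. Then $\lambda\|y\|_{L^2L^2}+\|\partial_ty\|_{L^2L^2}\lesssim\lambda^\sigma$. Integrating the term $\partial_tu$ of $f$ by parts gives $\|y\|_{L^\infty L^2}\lesssim1$. Moreover,
$$\tilde L(u-y)=\lambda y+(\tilde Y^a+\tilde n\tilde A^a)\partial_ay.$$
Apply $\tilde D+\tilde n\tilde A^a\partial_a$ to this identity. Since $A(\xi)^2=|\xi|^2_\gamma$ on vectors $(\xi\otimes H,K)$, we find
$$\|(\tilde D^2-\tilde n^2\tilde\gamma^{ab}\partial_a\partial_b)(u-y)\|_{L^1L^2}\lesssim\lambda^{1+\sigma},\qquad\|\partial_{t,x}(u-y)\|_{L^\infty L^2}\lesssim\lambda.$$
Now (3.9) with $\mu\sim\lambda^\sigma$ and Bernstein's inequality give $\|u-y\|_{L^pL^\infty}\lesssim\lambda^{(2+\sigma)/p+3/q}$. Also $\|y\|_{L^pL^\infty}\lesssim\lambda^{3/2+2(\sigma-1)/p}$. Take $p$ close to $2$. ∎

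Since $\delta\le\sigma$, Lemmas 3 and 5 show that $\|B_\delta\|_{L^2}\lesssim1$ implies $\|B_{\delta'}\|_{L^p}\lesssim1$ for some $p>2$ whenever
$$\delta'>2-s+\frac{1+\delta}{2(3-\delta)}.$$
The right side is less than $\delta$ on all of $[\frac14,\frac35]$. At $\delta=\frac14$ this is exactly the hypothesis $s>\frac{87}{44}$. Starting from $\delta=\frac35$, we reach $\delta=\frac14$ in finitely many steps.

At $\delta=\frac14$ we have $\sigma=\frac5{11}>\beta$ and $1+\frac\sigma2<\rho$. So Lemma 5 also applies to $V_\lambda$, by (3.5). Therefore
$$B(t):=B_{1/4}(t)+\sup_\lambda\frac{\|V_\lambda(t)\|_\infty}{\lambda^\rho b_\lambda}\quad\text{satisfies}\quad\int_IB^2\lesssim|I|^{1-2/p} \tag{3.10}$$
for some $p>2$.

We measure approximate solutions at a fixed time by
$$[u]_\lambda=\|u\|_2+\lambda^{-1}\|\partial u\|_2+B^{-1}\big(\lambda^{-\rho}\|u\|_\infty+\lambda^{-\beta}\|Lu\|_2+\lambda^{-\beta}\|\mathcal Cu\|_2\big).$$
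By (3.3), smooth multipliers at frequency $\lambda$ are bounded in this norm. We have shown
$$[V_\lambda]_\lambda\lesssim b_\lambda,\qquad[U_\lambda]_\lambda\lesssim\lambda^{1-s}.$$

In Case II we also need a bound for $U'$, which solves the equations of a different metric. Define $\lambda_d$ by $d=\lambda_d^{1/2-s}$. Since $\|(G-G')_\nu\|_\infty\lesssim B\min(d\nu,\nu^{-3/4})$, we have $\|G-G'\|_\infty\lesssim Bd^{3/7}\lesssim B\lambda_d^{\beta-1}$. Hence
$$[U'_\mu]_\mu+[V_\mu]_\mu\lesssim\mu^{1-s}(1+\mu/\lambda_d)^{1-\beta}.$$
As $2-2\beta<s-\frac12$, this yields
$$[U'_\mu]_\mu\lesssim\mu^{1-s}\quad(\mu\lesssim\lambda_d),\qquad[U'_\mu]_\mu[V_\nu]_\nu\lesssim\mu^{1-s}b_\nu\quad(\mu\sim\nu). \tag{3.11}$$

Sections 4–6 prove the central estimate.

**Proposition 6.** *In both cases, for every $\varepsilon>0$ there is $T=T(\varepsilon,s,R,R_0,m_0)>0$ such that, if $|I|\le T$, then*
$$\|V_\lambda(t)\|_2^2\le C_0\|V_\lambda(t')\|_2^2+\varepsilon b_\lambda^2$$
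*for all $\lambda$ and all $t,t'\in I$. The constant $C_0$ depends only on $R_0$.*

## 4. A trilinear normal form

Let $1\ll\lambda_1\lesssim\lambda_2$ and $\theta=\lambda_1^{-1/7}$. Write $\omega_j=\xi_j/|\xi_j|$ and $\alpha=|\omega_1\times\omega_2|$. Let $\mathfrak S$ be the class of bounded symbols $m(\gamma,\xi_1,\xi_2)$ with the following properties:

- they are supported where $|\xi_1|\sim\lambda_1$ and $|\xi_2|\sim|\xi_1+\xi_2|\sim\lambda_2$;
- each derivative in $\gamma$ or $|\xi_j|/\lambda_j$ costs $O(1)$;
- each derivative in $\omega_j$ costs $O((\alpha+\theta)^{-1})$.

For a uniformly positive bounded metric $\gamma(x)$, put
$$T_m(u_1,u_2)=\sum m(\gamma(x),\xi_1,\xi_2)[\hat u_1(\xi_1),\hat u_2(\xi_2)]e^{ix\cdot(\xi_1+\xi_2)}.$$

**Lemma 7.** *For $m\in\mathfrak S$, the operator $T_m:L^\infty\times L^2\to L^2$ has norm $O(\log\lambda_1)$. Its commutator with a scalar function $f$ in slot $j$ has norm $O(\log\lambda_1)(\theta\lambda_j)^{-3/4}\|f\|_{C^{3/4}}$.*

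*Proof.* A rapidly convergent Fourier expansion in $\gamma$ reduces us to $m$ independent of $\gamma$. Decompose dyadically according to $\alpha+\theta\sim\vartheta$. For each $\vartheta$, decompose $\omega_2$ into caps of radius $\vartheta$.

Each piece is a sum of $O(1)$ bumps adapted to products of coaxial boxes of dimensions $\lambda_j\times\vartheta\lambda_j\times\vartheta\lambda_j$. Its kernel therefore has $L^1$ norm $O(1)$. For fixed $\vartheta$, the sets of $\xi_2$ belonging to different caps have bounded overlap, and so do the sets of $\xi_1+\xi_2$. Orthogonality gives the bound $O(1)$ for each $\vartheta$.

For the commutator, the part of $f$ at frequencies $\gtrsim\theta\lambda_j$ is covered by the first bound. The part at frequencies $\ll\theta\lambda_j$ preserves the bounded overlap. For that part, use $|f(x-y_j)-f(x)|\lesssim\|f\|_{C^{3/4}}|y_j|^{3/4}$ and the rapid decay of each kernel for $|y_j|\gg(\theta\lambda_j)^{-1}$. ∎

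Now let $\lambda_1\le\lambda_2\le\lambda_3$. Let $q$ be supported in $\langle\xi_j\rangle\sim\lambda_j$, with bounded derivatives in $\gamma$ and $\xi_j/\lambda_j$. Define
$$\mathcal T_q=\int n\sum q(\gamma(x),\xi_1,\xi_2,\xi_3)[\hat u_1,\hat u_2,\hat u_3]e^{ix\cdot(\xi_1+\xi_2+\xi_3)}dx,\qquad \mathcal P=\lambda_1^{s-1}\prod_j[u_j]_{\lambda_j}.$$
Call the form *unmatched* if $|\xi_1+\xi_2+\xi_3|\gtrsim\lambda_3$ on the support of $q$. Otherwise call it *matched*. In that case $\lambda_2\sim\lambda_3$.

**Proposition 8.**

*(a) We always have $|\mathcal T_q|\lesssim B\lambda_1^{1/4}\mathcal P$. For unmatched forms, $|\mathcal T_q|\lesssim B^2\lambda_1^{1/4}\lambda_3^{-3/4}\mathcal P$. These bounds use only the $L^2$ and $L^\infty$ parts of the norms. They allow any bounded coefficient with $C^{3/4}$ norm $O(B)$.*

*(b) If $q$ is null, $\lambda_2\sim\lambda_3$ and $\lambda_1\gtrsim\lambda_3^{7/12}$, then*
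$$\mathcal T_q=\frac{d\mathcal K}{dt}+O(B^2\lambda_1^{-1/200}\mathcal P),\qquad|\mathcal K|\lesssim\lambda_1^{-1/200}\mathcal P.$$

*Proof.* Fourier series separate the variables of $q$. Then (a) follows from the $L^\infty\times L^2\times L^2$ inequality. In the unmatched case only frequencies $\gtrsim\lambda_3$ of the coefficient contribute.

In (b) we may assume that $\lambda_1$ is large. Move the multiplier on $u_3$ onto the product of the other two factors. This replaces $\xi_3$ by $-\xi_1-\xi_2$. Also replace $\gamma$ by $\gamma_{\le\lambda_3}$. Both errors obey the unmatched bound, and we are left with $\int nT_q(u_1,u_2)\cdot u_3$.

Let $\Phi_\iota=\sum\iota_j|\xi_j|_\gamma$. Up to sign there are four such functions. By Heron's formula their product is $\pm4|\xi_1\wedge\xi_2|_\gamma^2$. Two of them equal $\lambda_1$ times a uniformly smooth function, and two equal $\lambda_2$ times such a function. Hence
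$$\Phi_\iota^{-1}=\lambda_1^{-1}|\omega_1\wedge\omega_2|_\gamma^{-2}\times(\text{a uniformly smooth function}).$$

Let $\phi=\phi(\alpha^2/\theta^2)$ be a smooth cutoff to $\alpha\lesssim\theta$, equal to one near $\alpha=0$. Put
$$q^0=\phi\sum_\iota q_\iota,\qquad m=(1-\phi)\sum_\iota\frac{q_\iota}{i\Phi_\iota}.$$
Write $\circ_j$ for composition in slot $j$. By (2.3) and $\Pi_0=Z\mathcal C$,
$$q=q^0+i\sum_jm\circ_jA(\xi_j)+\sum_j\lambda_j^{-1}z_j\circ_j\mathcal C(\xi_j). \tag{4.1}$$
Because $q$ is null, the symbols $\theta^{-2}q^0$, $\lambda_1m$ and $z_j$ belong to $\mathfrak S$.

Set $\mathcal K=\int T_m(u_1,u_2)\cdot u_3$. Lemma 7 and Bernstein's inequality give $|\mathcal K|\lesssim\lambda_1^{3/2-s}(\log\lambda_1)\mathcal P$.

Differentiate $\mathcal K$, using $\partial_tu_j=(Y^a+nA^a)\partial_au_j+Lu_j$. Commute the coefficients out of the first two slots, and integrate by parts in the third. The terms containing $Y$ cancel because $\sum\xi_j=0$. The remaining main term is the form associated with the middle term of (4.1). The same operations express the last term of (4.1) through the $\mathcal Cu_j$.

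By Lemma 7, the errors are bounded by $B^2(\log\lambda_1)\mathcal P$ times the following factors.

| Source | Factor |
|---|---|
| $q^0$ | $\theta^2\lambda_1^{1/4}=\lambda_1^{-1/28}$ |
| $Lu_1$, $\mathcal Cu_1$, placed in $L^\infty$ by Bernstein's inequality | $\lambda_1^{3/2+\beta-s}\le\lambda_1^{-1/22}$ |
| $Lu_j$, $\mathcal Cu_j$ for $j=2,3$ | $\lambda_1^{-3/4}\lambda_3^\beta\lesssim\lambda_1^{-3/308}$ |
| commutators, derivatives of coefficients, $\gamma-\gamma_{\le\lambda_3}$ | $\lambda_1^{-3/4}\theta^{-3/4}\lambda_3^{1/4}\le\lambda_1^{-3/4}\lambda_3^\beta$ |

This proves (b). ∎

## 5. A symbol transported by the low frequencies

Fix a large frequency $\lambda$, and put
$$\kappa=\lambda^{7/12},\qquad\bar f=f_{\le2^{-10}\lambda}.$$
For a symbol $a(t,x,\zeta)=\int k_a(t,x,z)e^{-iz\cdot\zeta}dz$ supported in $|\zeta|\sim1$, define
$$\mathrm{Op}(a)u(x)=\int k_a(x,z)u(x-z/\lambda)\,dz,\qquad|a|_{(j)}=\int\sup_x|k_a(x,z)|\langle z\rangle^jdz.$$
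The operator $\mathrm{Op}(a)$ is bounded on every $L^p$ by $|a|_{(0)}$. Write $\|\cdot\|$ for the operator norm on $L^2$. The following bounds are immediate from the kernels:
$$|aa'|_{(j)}\lesssim|a|_{(j)}|a'|_{(0)}+|a|_{(0)}|a'|_{(j)},\qquad|\partial_\zeta a|_{(j)}\lesssim|a|_{(j+1)},$$
$$\|\mathrm{Op}(aa')\|\le|a|_{(0)}\|\mathrm{Op}(a')\|, \tag{5.1}$$
$$\|\mathrm{Op}(a)f-\mathrm{Op}(af)\|\lesssim\lambda^{-r}\|f\|_{C^{0,r}}|a|_{(1)}\qquad(0<r\le1), \tag{5.2}$$
$$\|\mathrm{Op}(a)^*-\mathrm{Op}(a^*)\|\lesssim\lambda^{-1}|\partial a|_{(1)}. \tag{5.3}$$

Homogeneous symbols are tacitly multiplied by a fixed annular cutoff equal to one on $\frac14\le|\zeta|\le4$. Let $X_0=D-nc^j(\bar\gamma,\zeta)\partial_j$. In this section $\partial^{(i)}$, for $i=0,1,2$, denotes $1$, $\partial_{t,x}$ and $\partial_{t,x}\partial$ respectively.

**Lemma 9.** *Let $F$ be a real null linear symbol and let $1\ll\nu\le\kappa$. Let $u$ be real, of frequency $\sim\nu$, with $[u]_\nu+\nu^{-1}\|\partial_tu\|_2\lesssim\nu^{1-s}$. Then there is a real symbol $\psi$ such that*
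$$\|\mathrm{Op}(X_0\psi-nF(\bar\gamma,\zeta)[u])\|\lesssim B^2\nu^{-1/200},\qquad\|\mathrm{Op}(\psi)\|\lesssim B\nu^{-3/4}\log\nu,$$
$$|\partial^{(i)}\psi|_{(j)}\lesssim\varpi_\nu\,\nu^{i+(2+j)/7},\qquad\text{where }\ \varpi_\nu=\min(B\nu^{-3/4},\nu^{3/2-s}).$$

*Proof.* Use the class $\mathfrak S$ with $(\lambda_1,\lambda_2)=(\nu,\lambda)$ and $(\xi_1,\xi_2)=(\eta,\lambda\zeta)$. Put $\Phi_\pm=\pm|\eta|_\gamma-c(\gamma,\zeta)\cdot\eta$, so that $\Phi_+\Phi_-=-|\eta\wedge\zeta|_\gamma^2/|\zeta|^2_\gamma$. With $\phi$ as above, let
$$m=(1-\phi)\sum_\pm\frac{F\,\Pi_\pm(\eta)}{i\Phi_\pm}.$$
As in (4.1),
$$F=F^0+im\,(A(\eta)-c\cdot\eta)+\nu^{-1}z\,\mathcal C(\eta),\qquad\theta^{-2}F^0,\ \nu m,\ z\in\mathfrak S.$$

Define $\psi(x,\zeta)=\sum_\eta m(\gamma_{\le\nu}(x),\eta,\lambda\zeta)\hat u(\eta)e^{ix\cdot\eta}$. It is real, because replacing $\eta$ by $-\eta$ conjugates $m$. Also $\mathrm{Op}(\psi)=T_m(u,\cdot)$, so Lemma 7 bounds $\mathrm{Op}(\psi)$.

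Compute $X_0\psi$ using the equation for $u$. Its difference from $nF(\bar\gamma,\zeta)[u]$ consists of three kinds of terms. Lemma 7 bounds their operator norms by $B^2\log\nu$ times:

- $\nu^{-1/28}$, for $F^0$;
- $\nu^{3/2+\beta-s}$, for $Lu$ and $\mathcal Cu$;
- $\nu^{-1/2}\theta^{-3/4}$, for commutators, derivatives of $\gamma_{\le\nu}$, and the differences between $\gamma$, $\bar\gamma$ and $\gamma_{\le\nu}$.

For the last assertion, the proof of Lemma 7 splits $m$ into $O(\theta^{-2})$ bumps. Each contributes $O(\nu^{-1}\theta^{-j}\|u\|_\infty)$ to $|\psi|_{(j)}$. Derivatives are handled by $\|\partial^{(i)}u\|_\infty\lesssim\varpi_\nu\nu^{1+i}$ and $\|\partial^{(i)}\gamma_{\le\nu}\|_\infty\lesssim\nu^i$. ∎

Write $\mathsf d_0=1$ and $\mathsf d_l=\partial_{\zeta_l}$ for $l=1,2,3$. Consider the operator
$$X=X_0+n\sum_{\nu\le\kappa}\sum_{l=0}^3F_{l,\nu}\,\mathsf d_l, \tag{5.4}$$
where each $F_{l,\nu}$ is a sum of $O(1)$ terms $F(\bar\gamma,\zeta)[u]$, with $F$ and $u$ as in Lemma 9.

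**Proposition 10.** *For each sufficiently large $\nu_0$ there is a real scalar symbol $e$, supported in $\frac13\le|\zeta|\le3$, with $\|\mathrm{Op}(Xe)\|\le C_{\nu_0}B^2$. Uniformly in $\nu_0$, and for $0\le j\le2$,*
$$\begin{gathered}|e-\chi^2|_{(0)}\lesssim\nu_0^{-1/6},\qquad|e|_{(j+1)}\lesssim\kappa^{j/7},\\ |\partial_{t,x}e|_{(j+1)}\lesssim\kappa^{j/7}\min(\kappa,B\lambda^\beta),\qquad|\partial_{t,x}\partial e|_{(1)}\lesssim B\lambda^{47/48}.\end{gathered} \tag{5.5}$$

*Proof.* Let $\psi_{l,\nu}$ be the symbol given by Lemma 9 for $F_{l,\nu}$. Let $\mathcal M_\nu$ be convolution in $\zeta$, at scale $\nu^{-1/6}$, with a fixed real $C_c^\infty$ function of integral one whose moments of orders $1,\dots,21$ vanish. Define recursively
$$e_{<\nu}=\chi^2+\sum_{\nu_0\le\nu'<\nu}e_{\nu'},\qquad e_\nu=-\sum_l\psi_{l,\nu}\,\mathcal M_\nu\mathsf d_le_{<\nu},\qquad e=\chi^2+\sum_{\nu_0\le\nu\le\kappa}e_\nu.$$
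Subscripts on $e$ denote steps of this recursion. The support grows by $O(\nu_0^{-1/6})$ in total.

Let $x_\nu$ be the maximum of $\nu^{-i-j/7}|\partial^{(i)}e_{<\nu}|_{(j+1)}$ over $0\le i\le2$ and $0\le j\le21$. The product rule gives
$$|\partial^{(i)}e_\nu|_{(j)}\lesssim x_\nu\varpi_\nu\,\nu^{i+(2+j)/7}\qquad(j\le21). \tag{5.6}$$
Since $|\mathcal M_\nu a|_{(j+1)}\lesssim\nu^{1/6}|a|_{(j)}$, the same holds for $j=22$ with an extra factor $\nu^{1/42}$. Hence
$$x_{2\nu}\le x_\nu\big(1+C\nu^{3/2-s+3/7+1/42}\big).$$
The exponent is negative, so $x_\nu\lesssim1$. Summing (5.6) now gives (5.5), because $\kappa^{19/28}\le\lambda^\beta$ and $\kappa^{47/28}=\lambda^{47/48}$.

The frequencies $\nu<\nu_0$ in (5.4) contribute at most $C_{\nu_0}B$ to $\|\mathrm{Op}(Xe)\|$. Suppress the index $l$. The rest of $Xe$ is the sum over $\nu_0\le\nu\le\kappa$ of
$$nF_\nu(1-\mathcal M_\nu)\mathsf de_{<\nu}-(X_0\psi_\nu-nF_\nu)\mathcal M_\nu\mathsf de_{<\nu}-\psi_\nu X_0\mathcal M_\nu\mathsf de_{<\nu}+n\sum_{\nu_0\le\nu'\le\nu}F_{\nu'}\mathsf de_\nu.$$
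The vanishing moments give $|(1-\mathcal M_\nu)\mathsf de_{<\nu}|_{(0)}\lesssim\nu^{-21/6+21/7}=\nu^{-1/2}$. By (5.6), $|\partial_{t,x}e_{<\nu}|_{(1)}\lesssim B\nu^{19/28}$. So by (5.1) and Lemma 9, the four operator norms are bounded respectively by
$$B\nu^{-1/4},\qquad B^2\nu^{-1/200},\qquad B^2\nu^{-1/14}\log\nu,\qquad B^2\nu^{-1/14}.$$
These are summable in $\nu$. ∎

## 6. Proof of Proposition 6

Write $b=b_\lambda$. Since $\|\partial_tV_\lambda\|_2\lesssim B\lambda b$, any bounded range of $\lambda$ is handled by taking $T$ small. In Case II, $\|V_\lambda\|_2\lesssim\lambda^{1-s}=(\lambda_d/\lambda)^{s-1/2}b$. So there we may assume $\lambda\lesssim\lambda_d$, and we allow constants to depend on $\varepsilon$.

Let $\tilde P=\sum_{\lambda/16\le\nu\le16\lambda}P_\nu$ and $v=\tilde PV$, so that $[v]_\lambda\lesssim b$. Let $S=\mathfrak g\Pi_+$, which is a real symmetric matrix. From now on $S$, $A$ and the projections are evaluated at $(\bar\gamma,\zeta)$. Write $(u,u')=\int u\cdot u'\,dx$. The modified energy is
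$$E=\operatorname{Re}(\mathrm{Op}(a)v,v),\qquad a=eS.$$
Here $e$ is given by Proposition 10 for the operator $X$ identified in Step 5. That operator does not depend on $e$.

Call a function of time *negligible* if it equals
$$\frac{d\mathcal K}{dt}+O_{\nu_0}(B^2b^2),\qquad\text{with }\ |\mathcal K|\lesssim(\lambda^{-1/400}+B\lambda^{\beta-1})b^2.$$

### Step 1. It suffices to show that $dE/dt$ is negligible

For any matrix symbol $\Theta$, the identity $\Pi_0=Z\mathcal C$ and (5.2)–(5.3) give
$$|(\mathrm{Op}(\Theta\Pi_0)v,v)|+|(\mathrm{Op}(\Pi_0^T\Theta)v,v)|\lesssim\big(B\lambda^{\beta-1}|\Theta|_{(1)}+\lambda^{-1}|\partial\Theta|_{(1)}\big)b^2. \tag{6.1}$$
Since $v$ is real and $\Pi_+(-\zeta)=\Pi_-(\zeta)$, we have
$$2\operatorname{Re}(\mathrm{Op}(\chi^2S)v,v)=(\mathrm{Op}(\chi^2\mathfrak g(1-\Pi_0))v,v).$$
With $E_0=\int|V_\lambda|^2_{\bar\gamma}\,dx$, it follows that
$$2E=E_0+O(\nu_0^{-1/6}+B\lambda^{\beta-1})b^2.$$

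The symmetry of $A$ gives $|dE_0/dt|\lesssim B\lambda^\beta b^2$. So $E_0$ changes by $O(\lambda^{\beta-1/2}b^2)$ on intervals of length $O(1/\lambda)$. Every interval of length $1/\lambda$ contains a time at which $B\lesssim\lambda^{1/2}$. If $dE/dt$ is negligible, we integrate it between such times near $t$ and $t'$. This gives
$$|E_0(t)-E_0(t')|\lesssim\Big(\nu_0^{-1/6}+\lambda^{-1/400}+C_{\nu_0}\int_IB^2\Big)b^2.$$
Choose first $\nu_0$, then the lower bound on $\lambda$, and then $T$ using (3.10). The proposition follows.

### Step 2. Differentiating the energy

Put $f=(D-nA^j(\bar\gamma)\partial_j)v$, so that $\|f\|_2\lesssim B\lambda^\beta b$. We have $D\bar\gamma=n\bar K+O_{L^\infty}(B)$. This follows from (3.4) and the commutator bound for $N\in C^{9/10}$ acting on $U\in C^{-1/4}$.

Let a prime denote differentiation of a symbol in $\gamma$, and set
$$T_1[U]=S'[K]-(A^{jT}S)'[J_j].$$
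The terms of order $\lambda$ in $dE/dt$ cancel, because $SA(\zeta)=A(\zeta)^TS$. Commutators with $N$ cost $O(Bb^2)$, by (3.4) and (5.2). Therefore
$$\begin{aligned}\frac{dE}{dt}={}&\operatorname{Re}\big(\mathrm{Op}\big((De)S-n(\partial_je)A^{jT}S+neT_1[\bar U]\big)v,v\big)+\sum_{\mu\le2^{-10}\lambda}\operatorname{Re}(n\Omega_\mu,v)\\&+\operatorname{Re}\big[(\mathrm{Op}(a)f,v)+(\mathrm{Op}(a)v,f)\big]+O(Bb^2),\end{aligned} \tag{6.2}$$
where
$$\Omega_\mu(x)=\int k_a(x,z)\,\dot A^j\big(\gamma_\mu(x-z/\lambda)-\gamma_\mu(x)\big)\,\partial_jv(x-z/\lambda)\,dz.$$

### Step 3. The terms containing $f$

Let $P'$ be a smooth even multiplier equal to one on $\frac14\le|\xi|/\lambda\le4$ and supported in $\frac15\le|\xi|/\lambda\le5$. Put
$$w=\operatorname{Re}P'\mathrm{Op}(e\Pi_+)v,\qquad w^\flat=\overline{\mathfrak g(\gamma)}\,w,$$
where the bar is again frequency truncation. Then
$$[w]_\lambda\lesssim b,\qquad\|w^\flat-\operatorname{Re}\mathrm{Op}(a)v\|_2\lesssim B\lambda^{\beta-1}b. \tag{6.3}$$
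To see the first bound, note that the principal terms of $[L,\mathrm{Op}(e\Pi_+)]$ and $\mathcal C\,\mathrm{Op}(e\Pi_+)$ vanish, by (2.3) and $\mathcal C\Pi_+=0$. The remaining terms are $O(B\lambda^\beta)$ by (3.3), (5.2) and (5.5). The second bound follows by commuting $P'$ with the kernel.

By (5.2) and $S\Lambda(\zeta)=0$, we may subtract $\Lambda\partial^2\tilde PM$ from $f$. Now use (5.3), (6.3) and $2\beta<1$. The second line of (6.2) becomes
$$2(f-\Lambda\partial^2\tilde PM,\ w^\flat)+O(B^2b^2).$$

Let $\bar L$ be the operator $L$ with coefficients $\bar G$. Then $f=\bar Lv+O_{L^2}(Bb)$. The Fourier supports give $(\bar Lv,w^\flat)=(\bar LV,w^\flat)$. Also,
$$\bar LV=LV+\bar n\dot A^j(\gamma-\bar\gamma)\partial_jV+\big((Y^j-\bar Y^j)+(n-\bar n)A^j(\gamma)\big)\partial_jV.$$
By Lemma 4, the second line of (6.2) therefore equals
$$2\big(\mathcal N+\bar n\dot A^j(\gamma-\bar\gamma)\partial_jV,\ w^\flat\big)+O(B^2b^2). \tag{6.4}$$

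Expand (6.4) into dyadic terms of three kinds:
$$Q(W_\mu,V_\nu),\qquad\dot A(h_\nu)\partial U'_\mu,\qquad\dot A(\gamma_\mu)\partial V_\nu.$$
The third kind occurs only for $\mu\gtrsim\lambda$ and $\nu\lesssim\mu$, because its coefficients have frequency $\ll\lambda$.

For frequencies above $1$, recover $\gamma$ from $U$ by $\hat\gamma(\eta)=-i\sum_a\eta_a\hat J_a/|\eta|^2$, and recover $h$ from $V$ in the same way. On $E_\pm$ this map equals $\mp iH/|\eta|_\gamma$, which is natural. By Lemma 2, each term is then a null form $\mathcal T_q$, once $\bar n$ and $\overline{\mathfrak g(\gamma)}$ are replaced by $n$ and $\mathfrak g(\gamma)$. The three symbols have sizes $1$, $\mu/\nu$ and $\nu/\mu$. The piece $h_1$ is $O(d)$ and needs only Proposition 8(a).

Order $\{\mu,\nu,\lambda\}$ as $\lambda_1\le\lambda_2\le\lambda_3$. Let $\mathfrak m\,b^2$ be the bound for the symbol size times $\mathcal P$.

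*In Case II*, (3.11) and $\lambda\lesssim\lambda_d$ let us take
$$\mathfrak m=(\lambda_1/\mu)^{s-1}(\nu/\lambda)^{1/2}\times(1,\ \mu/\nu,\ \text{or }\nu/\mu).$$

*In Case I*, order the two factors of $Q(U,U)$ so that $\mu\le\nu$. The terms with $\mu,\nu\ll\lambda$ see only frequencies $\sim\lambda$ of the coefficient $nQ_\gamma$. By Lemma 3 their sum is $O(\lambda^{-1}b\cdot B^2\lambda^{1/2}\cdot b)$. For the other terms, use the weight on the higher frequency, which gives
$$\mathfrak m=\Big(\frac{\lambda_1}{\min(\mu,\nu)}\Big)^{s-1}\frac{b_{\max(\mu,\nu)}}{b}\times(1\text{ or }\nu/\mu).$$

In both cases these formulas show three things:

1. Always, $\mathfrak m\lesssim(\lambda_3/\lambda_1)^{1/2}$.
2. For the terms $Q(W_\mu,V_\nu)$ with $\mu\ll\nu\sim\lambda$, we have $\mathfrak m\lesssim1$.
3. For every other matched term, $\mathfrak m\lesssim(\lambda_1/\lambda_3)^{s-3/2}$.

By item 1 and Proposition 8(a), each unmatched term is $O(B^2\lambda_3^{-1/4}b^2)$. These bounds are summable.

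Matched terms with $\lambda_1\ge\lambda_3^{7/12}$ have a negligible sum, by Proposition 8(b). Replacing the truncated coefficients in them costs $B^2\lambda^{-3/4}\lambda_1^{1/4}\mathfrak m\,b^2$, which is summable.

For the terms in item 3 with $\lambda_1<\lambda_3^{7/12}$, Proposition 8(a) gives the summable bound
$$B\lambda_1^{1/4}(\lambda_1/\lambda_3)^{s-3/2}b^2\lesssim B\lambda_3^{-1/20}b^2.$$

Only $2(nQ(W_{\le\kappa},v),w^\flat)$ remains. By (6.3), it equals
$$\operatorname{Re}\big(\mathrm{Op}(2ne\,Q_{\bar\gamma}(W_{\le\kappa},\cdot)^TS)v,v\big)+O(B^2b^2). \tag{6.5}$$

### Step 4. Frequencies $\kappa<\mu\le2^{-10}\lambda$ in the first line of (6.2)

Let $\eta$ and $\xi$ be the frequencies of $\gamma_\mu$ and $v$. The bilinear symbol of $\Omega_\mu$ is
$$\big(a(x,(\xi+\eta)/\lambda)-a(x,\xi/\lambda)\big)\,\dot A(\hat\gamma_\mu(\eta),i\xi).$$
By the fundamental theorem of calculus, it equals
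$$\int_0^1\!\!\int k_e(x,z)e^{-iz\cdot(\xi+\tau\eta)/\lambda}\Big[\Big(\eta\cdot\partial_\xi-\frac{iz\cdot\eta}\lambda\Big)S\Big](\xi+\tau\eta)\,\dot A(\hat\gamma_\mu(\eta),i\xi)\,dz\,d\tau.$$
So $(n\Omega_\mu,v)$ is a superposition of forms
$$\mathcal T_q\big(U_\mu(\cdot-\tau z/\lambda),\ v(\cdot-z/\lambda),\ k_e(\cdot,z)v\big).$$
The symbols have size $O(\langle z\rangle)$. They are null, because their physical parts are sums of scalar multiples of natural symbols. The term containing $eT_1[U_\mu]$ has the same form with $\tau=0$. Replacing $\bar\gamma$ by $\gamma$ and localizing the third factor to frequency $\sim\lambda$ cost $O(B^2b^2)$ in total.

By (3.3), translation by $O(|z|/\lambda)$ multiplies $[\cdot]_\mu$, for $\mu\le\lambda$, by $O(1+\lambda^{1/4-\beta}|z|^{3/4})$. Also,
$$[k_ev]_\lambda\lesssim\big(\|k_e\|_\infty+(\lambda^{-1}+B^{-1}\lambda^{-\beta})\|\partial_{t,x}k_e\|_\infty\big)b.$$
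Hence (5.5) gives
$$\int\langle z\rangle\mathcal P\,dz\lesssim(1+\lambda^{1/2-2\beta}\kappa^{2/7})b^2\lesssim b^2.$$
By Proposition 8(b), the sum over $\mu>\kappa$ is negligible.

### Step 5. Frequencies $\mu\le\kappa$

Taylor's formula gives
$$\sum_{\mu\le\kappa}\Omega_\mu=\mathrm{Op}\big(\partial_{\zeta_l}a\,\dot A(J_{l,\le\kappa},\zeta)\big)v+O_{L^2}\big(\lambda^{-1}B\kappa^{5/4}|a|_{(2)}b\big).$$
The error is $O(Bb)$ by (5.5). Including (6.5), what remains of $dE/dt$ is $\operatorname{Re}(\mathrm{Op}(\Sigma)v,v)$, where
$$\Sigma=(De)S+n\Big[-(\partial_je)A^{jT}S+(\partial_{\zeta_l}e)\,S\dot A(J_{l,\le\kappa},\zeta)+eT_2\Big],$$
$$T_2=T_1[U_{\le\kappa}]+\partial_{\zeta_l}S\,\dot A(J_{l,\le\kappa},\zeta)+2Q_{\bar\gamma}(W_{\le\kappa},\cdot)^TS.$$

Regard these matrices as bilinear forms on $\mathcal V$. Each of them vanishes on $E_-\times E_-$. This follows from $S=\Pi_+^T\mathfrak g\Pi_+$, $\Pi_+A^j\Pi_-=0$ and $(\partial_\zeta\Pi_+)\Pi_-=0$.

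On $E_+\times E_+$ we have $A^{jT}S=c^jS$. By Lemma 2(b), the symmetric parts of $S\dot A(J_{l,\le\kappa},\zeta)$ and $T_2$ there are $\sum_{\nu\le\kappa}F_{l,\nu}S$ and $\sum_{\nu\le\kappa}F_{0,\nu}S$. The $F_{l,\nu}$ are null linear symbols applied to $U_\nu$ and $W_\nu$. These coefficients define the operator $X$ in (5.4). The hypotheses of Lemma 9 hold by (3.2) and (3.11).

We conclude that
$$\Sigma=(Xe)S+n\Theta,$$
where the symmetric part of $\Theta$ vanishes on $E_+\times E_+$ and on $E_-\times E_-$. The first term contributes $O_{\nu_0}(B^2b^2)$, by Proposition 10 and (5.1). By (3.3) and (5.5),
$$|\Theta|_{(1)}\lesssim B\lambda^\beta,\qquad|\partial_{t,x}\Theta|_{(1)}\lesssim B\lambda^{47/48}.$$

By (5.3) we may replace $\Theta$ by its symmetric part. Then (2.3) gives
$$\Theta=\Pi_0^T\Theta+(1-\Pi_0)^T\Theta\Pi_0+\Xi A(\zeta)-A(\zeta)^T\Xi,\qquad\Xi=\frac{\Pi_-^T\Theta\Pi_+-\Pi_+^T\Theta\Pi_-}{2|\zeta|_{\bar\gamma}}.$$
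The first two terms contribute $O(B^2b^2)$, by (6.1). For the rest, the equation for $v$ and (5.2) give
$$\big(n\,\mathrm{Op}(\Xi A-A^T\Xi)v,v\big)=\frac1{i\lambda}\frac d{dt}(\mathrm{Op}(\Xi)v,v)+O\big(B\lambda^{\beta-1}|\Xi|_{(1)}+\lambda^{-1}|\partial_{t,x}\Xi|_{(0)}\big)b^2.$$
The symbol $\Xi$ obeys the same bounds as $\Theta$, so this is negligible. Hence $dE/dt$ is negligible, and Proposition 6 is proved. ∎

## 7. Proof of Theorem 1

### Uniqueness

In Case II, the equation for $D\gamma$ and Lemma 4 give $\|\partial_th_1\|_2\lesssim Bd$. For $\lambda\geq 2$ we have $\lambda\|h_\lambda\|_2\lesssim\|V_\lambda\|_2$. On a short interval, Proposition 6 therefore gives
$$d\le C\big(\|h(t_0)\|_{\mathbf B^{1/2}}+\|V(t_0)\|_{\mathbf B^{-1/2}}\big)+\tfrac12d.$$
By (P), these norms are equivalent to those in (b). Subdividing the interval proves (b).

### A priori bounds

Consider a solution satisfying (3.1) whose datum lies in $\mathcal H^{s'}$. Following [Tao], introduce the frequency envelope
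$$\mathsf c_\lambda=\lambda^{1-s'}\sup_\mu\ \min(\lambda/\mu,\mu/\lambda)^{1/20}\,\mu^{s'-1}\|U_\mu(t_0)\|_2 .$$
Apply Case I with $b_\lambda=\mathsf A(\mathsf c_\lambda+\varepsilon'\lambda^{1-s})$, where $\mathsf A<\infty$ is the least constant for which $\|U_\lambda\|_{L^\infty L^2}\le b_\lambda$. Proposition 6 with $\varepsilon=\frac12$ gives $\mathsf A^2\le C_0+\mathsf A^2/2$. Letting $\varepsilon'\to0$, we obtain
$$\|U_\lambda(t)\|_2\le\sqrt{2C_0}\,\mathsf c_\lambda\qquad\text{for }|t-t_0|\le T(s,s',R,R_0). \tag{7.1}$$

Iterating this argument gives $\|U_\lambda(t)\|_2\lesssim\mathsf c_\lambda$ on any interval where (3.1) holds. Since $(\lambda^{s'-1}\mathsf c_\lambda)\in\ell^2$, the solution lies in $C(I;\mathcal H^{s'})$.

If data converge in $\mathcal H^{s'}$, their envelopes converge in this weighted $\ell^2$ norm. So the high-frequency tails of the solutions are uniformly small. The low frequencies converge by (b). This proves (c), given (a).

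Now take $s'=s$. Choose $R_0$ to be twice the ellipticity constant of the datum. Since $C_0$ depends only on $R_0$, we can choose the bound $R$ in (3.1) so large that (7.1) improves it to $R/2$. By (3.2) and interpolation, $\gamma$ is Hölder continuous in time with values in $L^\infty$. So the ellipticity bound also improves for small $T$. By continuity, a smooth solution obeys (3.1) for a time $T$ depending only on the quantities in (a), as long as it exists.

### Smooth solutions

A smooth admissible datum has a smooth vacuum development [CB]. Since $-\Delta+|k|^2$ is invertible, the implicit function theorem foliates a neighborhood of the initial slice by slices with $\operatorname{tr}k=t$. On each slice, solve $\Delta_g y^i=0$ with $y^i-x^i$ periodic. For $t$ near $t_0$ these functions are coordinates. A time-dependent translation arranges $\int Y=0$.

This gives a smooth local solution of (1.1)–(1.2). By the a priori bounds, all its Sobolev norms stay bounded for $|t-t_0|\le T$. It therefore extends to that whole interval.

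### Rough solutions

It remains to approximate rough admissible data by smooth ones. Symmetric data need care, since the constraint map is not a submersion there [Mo].

**Lemma 11.** *Smooth admissible data are dense among admissible $\mathcal H^s$ data.*

*Proof.* Write $k=\frac{t_0}3g+\sigma$. For a metric $g'$ and a symmetric tensor with $g'$-trace-free part $\sigma'$, define
$$\Psi=\big(\mathrm{Scal}_{g'}+\tfrac23t_0^2-|\sigma'|^2,\ \sqrt{g'}\operatorname{div}_{g'}\sigma'\big).$$
This is a smooth map from an open subset of $\mathcal H^s$ to $H^{s-2}$.

Let $\mathbb K$ be the compact group of translations preserving $(g,k)$, and restrict $\Psi$ to $\mathbb K$-invariant tensors. It then takes values in the space $\mathcal Y$ of invariant pairs whose second component annihilates the Lie algebra of $\mathbb K$. We claim that its differential at $(g,\sigma)$ maps onto $\mathcal Y$.

The conformal variation $(4\varphi g,-2\varphi\sigma)$ has image $(8(-\Delta+|k|^2)\varphi,0)$. Let $\mathbb L$ be the conformal Killing operator. The variation $(0,\mathbb Lw)$ has image with second component $\sqrt g\operatorname{div}\mathbb Lw$. By [Ma], the operator $\operatorname{div}\mathbb L:H^s\to H^{s-2}$ is Fredholm, and its range is the annihilator of the $H^s$ conformal Killing fields.

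So the range of $d\Psi$ is closed and has finite codimension. An invariant functional that annihilates it annihilates the images of all variations, by averaging over $\mathbb K$. It therefore has the form $(0,\mathsf X)$ with $\mathsf X\in H^s$ and $\mathcal L_{\mathsf X}g=4\varphi g$, where $\varphi\in H^{s-1}$.

Put $\pi^{ij}=\sqrt g\,\sigma^{ij}$. Varying $\int\pi\cdot\mathcal L_{\mathsf X}g$, and using $\pi\cdot g=0$, gives
$$\int\pi\cdot(\mathcal L_{\mathsf X}\dot g-4\varphi\dot g)=0\quad\text{for all }\dot g.$$
Hence $\mathcal L_{\mathsf X}\pi=-4\varphi\pi$, that is, $\mathcal L_{\mathsf X}\sigma=-2\varphi\sigma$. The Lie derivative of the Hamiltonian constraint now gives $(-\Delta+|k|^2)\varphi=0$ in $H^{s-3}$. All products here are justified by (P). By (E) with $\tau=1-s$ and duality, $\varphi=0$.

So $\mathsf X$ preserves $(g,k)$. Then $\Delta \mathsf X^i=\mathsf X(\Delta x^i)=0$, so $\mathsf X$ is constant and lies in the Lie algebra of $\mathbb K$. This proves the claim.

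Choose finitely many smooth invariant variations which, together with those given by $(\varphi,w)$, map onto $\mathcal Y$. Let $(\hat g,\hat\sigma)$ be a mollification of $(g,\sigma)$ plus a linear combination of these variations. Mollification preserves invariance. By the implicit function theorem we can solve
$$\Psi\big((1+\varphi)^4\hat g,\ (1+\varphi)^{-2}(\hat\sigma+\mathbb L_{\hat g}w)\big)=0,$$
with $\varphi,w\in H^s$ and the coefficients of the combination all tending to zero as the mollification is removed.

The resulting equations for $w$ and $\varphi$ are the momentum and Lichnerowicz equations for smooth conformal data. So $w$ and $\varphi$ are smooth. Finally, by (E), harmonic coordinates for the new metrics converge to the identity in $H^{s+1}$. Passing to these coordinates preserves convergence in $\mathcal H^s$. ∎

Given an admissible $\mathcal H^s$ datum, take smooth approximations from Lemma 11. Their solutions exist on a common interval and are bounded in $L^\infty\mathcal H^s$. By (b) and interpolation, they converge in $C(I;\mathcal H^{s''})$ for every $s''<s$. Their lapses and shifts converge by (E). By (P), the limit is an $\mathcal H^s$ solution, and by (7.1) it lies in $C(I;\mathcal H^s)$. This proves (a) and completes the proof of Theorem 1. ∎
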